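\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\nG}{\nabla_\Gamma}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\title{Evolving surface finite element method for mean curvature flow through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Dziuk's parametric finite element method for surfaces in $\R^3$, combined with mesh refinement, converges to mean curvature flow for all time, through singularities and changes of topology. The limit is the level set flow, provided that this does not fatten. We begin by constructing smooth barrier functions from the viscosity solution. The scheme moves the nodes of a triangulation with the computed velocity, subject to one computable mesh condition, which subdivision can always enforce. It needs no surgery, no shape regularity and no test for self-intersection. We then localise the discrete energy bound and derive an error estimate which assumes no smoothness of the flow. Finally, we show that for mean convex initial surfaces the areas and normals also converge at every time.
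\end{abstract}

\section{Introduction}

This paper is about what a moving triangulation computes once the surface it approximates has become singular. We study the algorithm of Dziuk \cite{Dzi91} for mean curvature flow, which solves one linear finite element problem on the current polyhedral surface and then moves the nodes. Methods of this type are usually regarded as valid only up to the first singularity, with level set or phase field methods taking over afterwards \cite{DecDziEll05}. To our knowledge, convergence beyond a singularity has not been proved for any parametric finite element method.

Our starting point is the strategy of Elliott and Ranner \cite{EllRan15} for the Cahn--Hilliard equation on a surface with given velocity. They combine the transport formulae of an evolving triangulation \cite{DziEll07} with suitable test functions to obtain an energy bound, and pass to a weak solution using such bounds in place of smoothness. Test functions which leave the finite element space are projected back, at the price of nonlinear terms carrying a power of the mesh size. We apply this strategy when the velocity is the unknown and the energy is the area, weighted by a barrier function.

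We obtain two main results. The first is an error estimate, valid on every time interval, which compares the discrete surface with the level set flow and implies convergence of the enclosed region whenever that flow does not fatten. The second is convergence of area and normals whenever the flow loses no area at its singularities, as is the case for all mean convex surfaces.

\subsection{Mean curvature flow}

A family of closed surfaces $\Gamma(t)=\partial\Omega(t)$ in $\R^3$ moves by mean curvature if its velocity is
\begin{equation}\label{eq:mcf}
v=\Delta_\Gamma x=-H\nu .
\end{equation}
Every such flow becomes singular in finite time. It may be continued as the zero set of the viscosity solution $u$ of
\begin{equation}\label{eq:ls}
\partial_t u=\Big(\id-\frac{\nabla u\otimes\nabla u}{|\nabla u|^2}\Big):D^2u,\qquad u(\cdot,0)=u_0,
\end{equation}
where $u_0$ is a truncated signed distance to $\Gamma(0)$ \cite{CheGigGot91,EvaSpr91}.

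Parametric methods are by now well understood for smooth flows. Dziuk's method has been analysed for curves in \cite{Dzi94,Bai26}, and for surfaces with elements of degree at least six in \cite{Li21} and at least three in \cite{BaiLi24}. The first convergence proof for closed surfaces, for a different scheme, is due to Kov\'acs, Li and Lubich \cite{KovLiLub19}. Recent work treats schemes with tangential motion \cite{DecSty26,HuaLiTan26,YLi26a,YLi26b}. These analyses compare the discrete surface with a smooth solution. Kov\'acs \cite{Kov24} computes past singularities by numerical surgery, but does not prove convergence there.

Convergence past singularities is known for methods which represent the surface implicitly: threshold dynamics \cite{BarGeo95,Eva93}, difference schemes for \eqref{eq:ls} \cite{CraLio96}, phase field schemes \cite{NocVer97} and minimising movements \cite{Cha04}. Closer to our setting, the constructions of \cite{Bra78,KimTon17,BueLeoMasSag25} move a varifold by a mean curvature that is mollified in the ambient space. They do not involve a finite element problem on the surface.

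For Dziuk's method with linear elements, time step $\tau$ and mesh parameter $h$, we will show that
\begin{equation*}
\big|\Gamma_h(t)\cap\{|u(\cdot,t)|\ge\delta\}\big|+\int_{\{|u(\cdot,t)|\ge\delta\}}\big|w_h(t)-1_{\{u(\cdot,t)<0\}}\big|\dd x\le C_\delta\Big(\tau+\frac{h^2}{\tau}\Big)
\end{equation*}
for all $0\le t\le T$ and $0<\delta\le1$. Here $T$ is arbitrary, the first term is an area and $w_h(t)$ is the winding number of the discrete surface $\Gamma_h(t)$. The proof is a discrete version of the argument of Ilmanen \cite[Section 10]{Ilm94} and Ambrosio and Soner \cite{AmbSon96}, which shows that a flow satisfying Brakke's inequality \cite{Bra78} stays inside the level set flow. The main new step is a Brakke inequality for the fully discrete scheme, on meshes which need not be shape regular and with no pointwise control of the velocity.

The result has limits. It requires $h^2/\tau\to0$. We show that refinement always achieves the mesh condition, but we do not bound the number of triangles this takes. A computation without refinement is covered for as long as it satisfies the condition.

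\subsection{Outline of paper}

Section two recalls the level set flow and constructs the barrier functions. In the third section we introduce the scheme and show that it can be continued for all time. The fourth section contains the localised energy bounds. These are combined with the barriers in Section five to give the error estimate and the convergence theorem. The sixth section applies the results to mean convex and to generic initial surfaces.

We write $c$ for absolute constants and $C$ for constants which depend only on the final time $T$ and on the numbers $R$ and $A$ in \eqref{eq:u0} and \eqref{eq:init}. A Gronwall argument produces constants of the form $C\exp(C\delta^{-2})$, which we denote by $C_\delta$. Matrices and tensors carry the Frobenius norm.

\section{The continuous problem}

This section fixes the notion of solution and extracts from it the smooth functions against which the scheme will be tested.

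\subsection{Assumptions on the evolving surface}

We assume that, for some $R\ge1$,
\begin{equation}\label{eq:u0}
u_0\colon\R^3\to[-1,1]\ \text{ is $1$-Lipschitz},\qquad u_0(x)=1\ \text{ for }|x|\ge R .
\end{equation}
We will use the following standard facts.

\begin{proposition}[Level set flow \cite{BarSonSou93,CheGigGot91,EvaSpr91}]\label{prop:ls}
Problem \eqref{eq:ls} has a unique bounded, uniformly continuous viscosity solution. It satisfies $|u|\le1$, $u(x,t)=1$ for $|x|\ge R$, and
\begin{equation}\label{eq:modulus}
|u(x,t)-u(y,s)|\le|x-y|+2|t-s|^{1/2}.
\end{equation}
The evolution of a level, sublevel or superlevel set depends only on its initial position. If $F=\{u\ge a\}$ or $F=\{-u\ge a\}$, then $1_F$ is a viscosity subsolution. In particular, let $(y_0,t_0)\in F$ with $t_0>0$, and let $\Psi$ be smooth, with $\Psi(y_0,t_0)=0$ and $\Psi\ge0$ on $F$ near $(y_0,t_0)$. Then at this point
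\begin{equation}\label{eq:setsub}
\partial_t\Psi\le(\id-p\otimes p):D^2\Psi,
\end{equation}
where $p=\nabla\Psi/|\nabla\Psi|$ if $\nabla\Psi\ne0$, and $p$ is some vector with $|p|\le1$ otherwise.
\end{proposition}

The bound \eqref{eq:modulus} comes from comparison with translates of $u$ and with functions of $|x-y|^2+4t$. We set
\[
\Gamma(t)=\{u(\cdot,t)=0\},\qquad\Omega(t)=\{u(\cdot,t)<0\},\qquad\chi(t)=1_{\Omega(t)},
\]
and say that the flow is \emph{not fat} at time $t$ if $\vol\Gamma(t)=0$.

A point $(x,t)$ with $t>0$ and $x\in\Gamma(t)$ is \emph{regular} if, in a space-time neighbourhood, $u$ has the same sign as a smooth function with non-vanishing spatial gradient. We write $\Gamma_{\rm reg}(t)$ for the set of such $x$, and $H$ for its mean curvature. Near a regular point the signed distance to $\Gamma(t)$ is smooth in space and time.

\subsection{Barrier functions}

We have no control of the tangent planes of the discrete surface. We therefore need functions which satisfy a differential inequality for every plane at once. Such an inequality survives mollification, a fact exploited for Bellman equations by Krylov \cite{Kry00}.

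\begin{lemma}[Barriers]\label{lem:barrier}
Let $0<\delta\le1$ and fix a sign $\pm$. There is a smooth function $f\colon\R^3\times[0,\infty)\to[0,1]$ such that
\begin{equation}\label{eq:f1}
f=1\ \text{ on }\{\pm u\ge\delta\},\qquad f=0\ \text{ on }\{\pm u\le\delta/2\},\qquad|\partial_t^iD^jf|\le c_{ij}\delta^{-2i-j},
\end{equation}
and, for every orthogonal projection $P$ of rank two,
\begin{equation}\label{eq:f2}
\partial_tf\le P:D^2f+c\,\delta^{-2}f .
\end{equation}
\end{lemma}

\begin{proof}
Let $F=\{\pm u\ge3\delta/4\}$, $r=\delta/8$ and $k(z)=(1-|z|^2/r^2)_+^2$. Define
\[
f_0(x,t)=\sup\{k(x-y):(y,t)\in F\},
\]
with $\sup\emptyset=0$. This function is upper semicontinuous and equals one on $F$. By \eqref{eq:modulus} it vanishes on $\{\pm u\le5\delta/8\}$. Fix $P$. We claim that, in the viscosity sense for $t>0$,
\begin{equation}\label{eq:f0}
\partial_tf_0\le P:D^2f_0+20r^{-2}f_0 .
\end{equation}

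Let a smooth function $\psi$ touch $f_0$ from above at $(x_0,t_0)$. If $f_0(x_0,t_0)=0$, then $\psi$ has a local minimum there and the inequality is clear. Otherwise $f_0(x_0,t_0)=k(z)$, where $z=x_0-y_0$, $(y_0,t_0)\in F$ and $\rho:=|z|/r<1$. Since $\psi(\cdot,t_0)$ touches $k(\cdot-y_0)$ from above, at $(x_0,t_0)$ we have
\[
\nabla\psi=\nabla k(z),\qquad D^2\psi\ge D^2k(z)=-4r^{-2}(1-\rho^2)\id+8r^{-4}z\otimes z .
\]
For a matrix $B$, put $x(y)=x_0+B(y-y_0)$ and
\[
\Psi(y,t)=\psi(x(y),t)-k(x(y)-y).
\]
Then $\Psi$ is admissible in \eqref{eq:setsub}, and $\nabla\Psi(y_0,t_0)=\nabla k(z)$ for every $B$.

If $z=0$, we take $B=0$. Then $D^2\Psi=4r^{-2}\id$, so $\partial_t\psi\le12r^{-2}$. Since $P:D^2\psi\ge-8r^{-2}$ and $f_0(x_0,t_0)=1$, this gives \eqref{eq:f0}.

If $z\ne0$, then $\nabla k(z)$ is a non-zero multiple of $z$. Choose orthonormal bases $(e_1,e_2)$ of $z^\perp$ and $(e_1,e_2')$ of the range of $P$, with the same first vector and with $\gamma:=e_2\cdot e_2'\ge0$. Take $B$ with $Be_1=e_1$ and $Be_2=e_2'$, and let $b=e_2'-e_2$. Then \eqref{eq:setsub} reads
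\[
\partial_t\psi\le P:D^2\psi-b\cdot D^2k(z)b .
\]
We have $(b\cdot z)^2=|z|^2(1-\gamma^2)$ and $|b|^2=2(1-\gamma)\le2(1-\gamma^2)$. Hence
\[
b\cdot D^2k(z)b\ge8r^{-2}(1-\gamma^2)(2\rho^2-1)\ge-8r^{-2}(1-\rho^2)^2=-8r^{-2}k(z),
\]
and the claim is proved.

Inequality \eqref{eq:f0} also holds in the sense of distributions; compare \cite{Ish95}. Indeed, $g=e^{-20t/r^2}f_0$ is a bounded subsolution of $\partial_tg\le P:D^2g$. Its sup-convolutions in $(x,t)$ are semiconvex, decrease to $g$, and are eventually subsolutions on any given compact subset of $\{t>0\}$. They satisfy the inequality almost everywhere by Alexandrov's theorem, and the singular parts of their Hessians are non-negative. So they satisfy it as distributions, and so does $g$.

Finally, let $f(x,t)=\int f_0(x+y,t+s)\kappa(y,s)\dd y\dd s$, where $\kappa\ge0$ is a parabolically scaled mollifier with compact support in $\{|y|<\delta/16,\ 0<s<(\delta/32)^2\}$. By \eqref{eq:modulus}, these translations change $u$ by at most $\delta/8$. This gives \eqref{eq:f1}, and \eqref{eq:f2} follows from \eqref{eq:f0}.
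\end{proof}

\section{Finite element approximation}

We now describe the discrete surfaces, the rule which moves them and the changes of mesh that are allowed between steps.

\subsection{Evolving triangulation and transport formulae}

A \emph{discrete surface} $\Gamma$ is a finitely triangulated, closed, oriented two-dimensional manifold, together with a continuous map $x$ into $\R^3$ which is affine on each triangle. It may be disconnected and may intersect itself. Integrals over $\Gamma$ are sums of integrals over its triangles, and we omit the area element. Thus the area $|\Gamma|$, and the area $|\Gamma\cap B|$ lying in a set $B\subset\R^3$, are counted with multiplicity. We call $\Gamma$ \emph{non-degenerate} if every triangle $K$ has positive area. In that case $R_K$ denotes the circumradius of $K$.

Let $\nu$ be the unit normal given by the orientation. The winding number $w$ of $\Gamma$ is the integer valued function of compact support which satisfies
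\begin{equation}\label{eq:wind}
\int_{\R^3}w\,\nabla\cdot\xi\dd x=\int_\Gamma\xi\cdot\nu\qquad\text{for all }\xi\in C^1(\R^3;\R^3).
\end{equation}
For an embedded boundary with outward normal it is the indicator function of the enclosed region. By \eqref{eq:wind} and the Sobolev inequality,
\begin{equation}\label{eq:iso}
|Dw|(B)\le|\Gamma\cap B|,\qquad\int_{\R^3}|w|\dd x\le\int_{\R^3}|w|^{3/2}\dd x\le c|\Gamma|^{3/2}.
\end{equation}

Let $\Gamma$ be non-degenerate. We write $P=\id-\nu\otimes\nu$, and $\nG$ for the tangential gradient on each triangle, taken row by row for vectors. Thus $\nG x=P$ and $|P|^2=2$. The finite element space $S(\Gamma)$ consists of the continuous, piecewise affine, $\R^3$-valued functions on the triangulated manifold. We use the bilinear forms
\[
m(\zeta,\xi)=\int_\Gamma\zeta\cdot\xi,\qquad a(\zeta,\xi)=\int_\Gamma\nG\zeta:\nG\xi .
\]
Given $Z\in S(\Gamma)$, replacing $x$ by $x+Z$ moves the nodes and defines a discrete surface $\widehat\Gamma$ with winding number $\widehat w$. The next lemma replaces the transport formulae of \cite{DziEll07,EllRan15} over one time step. Its first part is a weighted form of an inequality familiar from \cite{Ban01,BarGarNur20}.

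\begin{lemma}[Transport of area and volume]
For every continuous $\varphi\ge0$ on $\R^3$,
\begin{align}
\int_{\widehat\Gamma}\varphi&\le\int_\Gamma\varphi(x+Z)\Big(1+P:\nG Z+\tfrac12|\nG Z|^2\Big),\label{eq:tarea}\\
\int_{\R^3}|\widehat w-w|\,\varphi\dd x&\le\int_\Gamma\big(2+|\nG Z|^2\big)\,|Z|\int_0^1\varphi(x+sZ)\dd s .\label{eq:tvol}
\end{align}
\end{lemma}

\begin{proof}
Let $Y_s=x+sZ$ and $J_s=\partial_1Y_s\times\partial_2Y_s$, in oriented orthonormal coordinates on each triangle. Then $|J_s|\le\frac12|P+s\nG Z|^2$. Taking $s=1$ gives \eqref{eq:tarea}. By \eqref{eq:wind} and Stokes' theorem on $\Gamma\times[0,1]$, for $\psi=\nabla\cdot\xi$,
\[
\int_{\R^3}(\widehat w-w)\psi\dd x=\int_0^1\int_\Gamma\psi(Y_s)\,Z\cdot J_s\dd s .
\]
Every smooth $\psi$ is of this form, so $(\widehat w-w)\dd x$ is the push-forward of the measure with density $Z\cdot J_s$. Since $|J_s|\le2+|\nG Z|^2$, we obtain \eqref{eq:tvol}.
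\end{proof}

\subsection{Finite element scheme}

Given a non-degenerate surface $\Gamma^n$ and a time step $\tau_n>0$, Dziuk's scheme \cite{Dzi91} is: find $V^n\in S(\Gamma^n)$ such that
\begin{equation}\label{eq:scheme}
m(V^n,\zeta)+a(x+\tau_nV^n,\zeta)=0\qquad\text{for all }\zeta\in S(\Gamma^n).
\end{equation}
The nodes are then moved by $Z^n=\tau_nV^n$, which gives a surface $\widehat\Gamma^{n+1}$. In terms of the mass matrix $\mathcal M$ and stiffness matrix $\mathcal S$ of $\Gamma^n$, the old and new nodal positions are related by
\begin{equation}\label{eq:matrix}
(\mathcal M+\tau_n\mathcal S)\widehat X=\mathcal MX .
\end{equation}

\begin{definition}[Discrete flow]\label{def:flow}
Let $\tau,h>0$ and $\E\ge0$. A discrete flow consists of times $0=t_0<\dots<t_{N-1}\le T<t_N$, with $\tau_n=t_{n+1}-t_n\in[\tau/2,\tau]$, and non-degenerate surfaces $\Gamma^0,\dots,\Gamma^N$, such that the following hold for $n<N$.
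\begin{enumerate}
\item[(a)] The solution of \eqref{eq:scheme} satisfies the mesh condition
\begin{equation}\label{eq:mesh}
R_K\big(1+|\nG Z^n|\big)\le h\qquad\text{on every triangle $K$ of }\Gamma^n .
\end{equation}
\item[(b)] There are numbers $e_n\ge0$, with $\sum_ne_n\le\E$, such that
\begin{equation}\label{eq:remesh}
\int_{\Gamma^{n+1}}\varphi\le\int_{\widehat\Gamma^{n+1}}\varphi+e_n,\qquad\norm{w^{n+1}-\widehat w^{n+1}}_{L^1(\R^3)}\le e_n
\end{equation}
for all $1$-Lipschitz functions $\varphi\colon\R^3\to[0,1]$.
\end{enumerate}
For $t_n\le t<t_{n+1}$ we write $\Gamma_h(t)=\Gamma^n$, $w_h(t)=w^n$ and $V_h(t)=V^n$.
\end{definition}

\begin{remark}
If $\Gamma^{n+1}$ is $\widehat\Gamma^{n+1}$ itself, or any subdivision of it, then (b) holds with $e_n=0$. Positive values of $e_n$ allow for coarsening, for cutting thin necks and for deleting small components, but none of these is needed. In (a), $|\nG Z^n|$ is the relative deformation of a triangle during one step. The condition imposes no lower bound on the size or the angles of a triangle.
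\end{remark}

One way to enforce \eqref{eq:mesh} is the following \emph{refinement loop}. Fix $\tau_n$ and solve \eqref{eq:scheme}. If \eqref{eq:mesh} fails, divide each triangle into four through the midpoints of its edges and solve again. When \eqref{eq:mesh} holds, call the current triangulation $\Gamma^n$ and move the nodes.

\begin{theorem}[Well-posedness of the finite element scheme]\label{thm:wp}
On any non-degenerate surface, \eqref{eq:scheme} has a unique solution and the refinement loop terminates. The moved surface is non-degenerate for all but countably many values of $\tau_n$. Hence, for any $\tau,h,T>0$, every non-degenerate surface has a subdivision from which a discrete flow with $\E=0$ starts. Furthermore, every discrete flow satisfies
\begin{equation}\label{eq:energy}
|\Gamma^n|+\sum_{j<n}D^j\le|\Gamma^0|+\E,\qquad D^j:=\int_{\Gamma^j}\tau_j|V^j|^2+\tfrac12|\nG Z^j|^2 .
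\end{equation}
\end{theorem}

We give the proof at the end of this section, after recording what the mesh condition provides.

\subsection{Geometric estimates}

Here and in Section \ref{sec:local} we consider one step of a discrete flow and drop the index from $\Gamma^n$, $\widehat\Gamma^{n+1}$, $V^n$, $Z^n$ and $D^n$. We write
\[
\eta=\tau+h^2/\tau
\]
and assume that $\eta\le1$. We will often use that
\begin{equation}\label{eq:eta}
\tau_n\le\eta,\qquad2h\le\eta,\qquad h^2\le2\eta\tau_n .
\end{equation}
For a function $g$ on $\Gamma$, let $[g]$ be the piecewise constant function equal to $\sup_K|g|$ on each triangle $K$.

\begin{lemma}[Consistency]\label{lem:cons}
If $\zeta\colon\Gamma\to\R^3$ is continuous and of class $C^2$ on each closed triangle, then
\begin{equation}\label{eq:cons}
\big|m(V,\zeta)+a(x+Z,\zeta)\big|\le ch\int_\Gamma|V|\,[\nG\zeta]+[\nG^2\zeta].
\end{equation}
\end{lemma}

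\begin{proof}
By \eqref{eq:scheme} we may replace $\zeta$ on the left by $\zeta-I_h\zeta$, where $I_h$ is nodal interpolation. Since $\diam K\le2R_K\le2h$, we have $|\zeta-I_h\zeta|\le2h[\nG\zeta]$.

For the gradient we recall the circumradius estimate; see \cite{KobTsu14}. Let $g$ be a component of $\zeta-I_h\zeta$. Its derivative in the direction of an edge of $K$ vanishes somewhere on that edge, so it is bounded on $K$ by $[\nG^2\zeta]\diam K$. We use the two edges which meet at the largest angle $\alpha$. Since $\diam K=2R_K\sin\alpha$, we obtain
\[
|\nG g|\le\frac{2\diam K}{\sin\alpha}[\nG^2\zeta]=4R_K[\nG^2\zeta].
\]
It remains to note that $R_K|P+\nG Z|\le\sqrt2\,h$ by \eqref{eq:mesh}.
\end{proof}

Large displacements will be measured with the function
\[
\theta(z)=\frac{|z|^2}{1+|z|^2},\qquad\theta(z)\le\min\{1,|z|^2\}\le2\theta(z).
\]

\begin{lemma}
On each triangle $K$,
\begin{equation}\label{eq:corner}
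\int_K[V]^2\le64\int_K|V|^2,\qquad\int_K[\theta(Z)]\le64\int_K\theta(Z).
\end{equation}
\end{lemma}

\begin{proof}
The maximum of $|V|$ is attained at a vertex. The barycentric coordinate of this vertex is at least $3/4$ on a set of area $|K|/16$. On that set $|V|\ge[V]/2$, and hence $\theta(Z)\ge[\theta(Z)]/4$.
\end{proof}

\subsection{Proof of finite element scheme well-posedness}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
The form $b=m+\tau_na$ is symmetric and positive definite, so \eqref{eq:scheme} is uniquely solvable. Let $V_j$ be the solution after $j$ refinements of a surface $\Gamma$. Refinement does not change the surface, and the finite element spaces are nested. Therefore, for $i<j$,
\[
b(V_j-V_i,V_j-V_i)=b(V_j,V_j)-b(V_i,V_i),\qquad b(V_j,V_j)\le a(x,x)/\tau_n .
\]
It follows that $\nG V_j$ converges in $L^2(\Gamma)$. In particular $\max_K\norm{\nG V_j}_{L^2(K)}\to0$, where $K$ runs over the triangles of the $j$th mesh. Each of these is similar to a triangle of $\Gamma$, so $R_K\le c_\Gamma|K|^{1/2}$ with $c_\Gamma$ independent of $j$. Thus
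\[
R_K\big(1+\tau_n|\nG V_j|\big)\le c_\Gamma\big(|K|^{1/2}+\tau_n\norm{\nG V_j}_{L^2(K)}\big)\to0
\]
uniformly in $K$, and the loop terminates.

For each $j$, \eqref{eq:matrix} shows that the squared area of a moved triangle is a rational function of $\tau_n$ which is positive at $\tau_n=0$. It has finitely many zeros. Only countably many values of $\tau_n$ are therefore excluded, and we can choose an admissible $\tau_n\in[\tau/2,\tau]$ at every step. This gives the discrete flow.

Finally, testing \eqref{eq:scheme} with $Z$ gives $\int_\Gamma P:\nG Z=-\int_\Gamma(\tau_n|V|^2+|\nG Z|^2)$. By \eqref{eq:tarea} with $\varphi=1$ we obtain $|\widehat\Gamma|+D\le|\Gamma|$. Applying \eqref{eq:remesh} and summing proves \eqref{eq:energy}.
\end{proof}

\section{Localised bounds on the finite element scheme}\label{sec:local}

The aim of this section is to put a weight into the energy bound. The obstacle is that the weight in \eqref{eq:tarea} is evaluated at $x+Z$, and $Z$ is small only in $L^2$. The bound \eqref{eq:energy} alone does not prevent a tiny part of the surface from being stretched to a large area and carried a long way in one step. We first rule this out.

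\subsection{Large displacements}

\begin{lemma}\label{lem:jump}
In each step of a discrete flow,
\begin{equation}\label{eq:jump}
\int_\Gamma\theta(Z)\big(1+|\nG Z|^2\big)\le c\,\eta D .
\end{equation}
\end{lemma}

\begin{proof}
First, $\int_\Gamma\theta(Z)\le\int_\Gamma|Z|^2\le\tau_nD$. Next, let $g(z)=\theta(z)z$. Its second derivatives are bounded, and
\[
\theta\,\id\le Dg=\theta\,\id+\frac{2z\otimes z}{(1+|z|^2)^2}\le3\theta\,\id .
\]
We take $\zeta=g(Z)$ in Lemma \ref{lem:cons}. Then $m(V,\zeta)\ge0$ and
\[
(P+\nG Z):\nG\zeta\ge\theta(Z)\big(|\nG Z|^2-3\sqrt2\,|\nG Z|\big)\ge\tfrac12\theta(Z)|\nG Z|^2-9\theta(Z).
\]
Since $\nG Z$ is constant on each triangle, \eqref{eq:cons} gives
\[
\tfrac12\int_\Gamma\theta(Z)|\nG Z|^2\le9\tau_nD+ch\int_\Gamma|V|\,[\theta(Z)]\,|\nG Z|+ch\int_\Gamma|\nG Z|^2 .
\]
By Young's inequality, \eqref{eq:corner} and $\theta\le1$, the middle term is at most
\[
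\tfrac14\int_\Gamma\theta(Z)|\nG Z|^2+ch^2\int_\Gamma|V|^2 .
\]
We absorb the first part on the left and conclude with \eqref{eq:eta}.
\end{proof}

\subsection{A discrete Brakke inequality}

\begin{theorem}\label{thm:brakke}
Let $f\in C^3(\R^3;[0,1])$ have derivatives of orders one to three bounded by $L\ge1$. In each step of a discrete flow,
\begin{equation}\label{eq:brakke}
\int_{\widehat\Gamma}f^2-\int_\Gamma f^2+\frac18\int_\Gamma f^2\big(\tau_n|V|^2+|\nG Z|^2\big)\le-2\tau_n\int_\Gamma f\,P:D^2f+cL^4\eta\big(D+\tau_n|\Gamma|\big).
\end{equation}
\end{theorem}

\begin{proof}
Let $\varphi=f^2$. Functions written without an argument are evaluated at $x$, and $\nabla$ and $D^2$ are derivatives in $\R^3$.

We start from the transport inequality \eqref{eq:tarea}. Taylor's theorem gives $\varphi(x+Z)\le\varphi+\nabla\varphi\cdot Z+cL^2|Z|^2$. The difference $q=f(x+Z)-f$ satisfies $q^2\le2L^2\theta(Z)$, and $\varphi(x+Z)-\varphi=2fq+q^2$. By Young's inequality,
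\[
\big(\varphi(x+Z)-\varphi\big)\Big(P:\nG Z+\tfrac12|\nG Z|^2\Big)\le\tfrac18\varphi|\nG Z|^2+cq^2\big(1+|\nG Z|^2\big).
\]
Using Lemma \ref{lem:jump} and $\int_\Gamma|Z|^2\le\eta D$, we obtain
\begin{equation}\label{eq:b1}
\int_{\widehat\Gamma}\varphi-\int_\Gamma\varphi\le\int_\Gamma\big(\nabla\varphi\cdot Z+\varphi\,P:\nG Z\big)+\frac58\int_\Gamma\varphi|\nG Z|^2+cL^2\eta D .
\end{equation}

To rewrite the first integral on the right, we test the scheme with $\zeta=\varphi Z+\tau_n\nabla\varphi$. Its gradient is
\[
\nG\zeta=\varphi\nG Z+Z\otimes P\nabla\varphi+\tau_nD^2\varphi\,P .
\]
Let $\mathcal R=m(V,\zeta)+a(x+Z,\zeta)$. Expanding, and using $P:D^2\varphi=2f\,P:D^2f+2|P\nabla f|^2$, we find
\begin{equation}\label{eq:b2}
\begin{aligned}
\int_\Gamma\big(\nabla\varphi\cdot Z+\varphi\,P:\nG Z\big)
&=\mathcal R-2\tau_n\int_\Gamma f\,P:D^2f-\int_\Gamma(I_1+I_2+I_3)\\
&\quad-\int_\Gamma\big(\tau_n\varphi|V|^2+\varphi|\nG Z|^2+2\tau_n|P\nabla f|^2\big),
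\end{aligned}
\end{equation}
where
\[
I_1=Z\cdot P\nabla\varphi,\qquad I_2=\nG Z:(Z\otimes P\nabla\varphi),\qquad I_3=\tau_n\nG Z:(D^2\varphi\,P).
\]
Since $\nabla\varphi=2f\nabla f$ and $|D^2\varphi\,P|\le2L(f+|P\nabla f|)$, Young's inequality gives
\begin{align*}
|I_1|&\le\tfrac23\tau_n\varphi|V|^2+\tfrac32\tau_n|P\nabla f|^2,\\
|I_2|&\le\tfrac1{16}\varphi|\nG Z|^2+cL^2|Z|^2,\\
|I_3|&\le\tfrac1{16}\varphi|\nG Z|^2+\tfrac12\tau_n|P\nabla f|^2+cL^2\big(\tau_n^2+\tau_n|\nG Z|^2\big).
\end{align*}
The terms containing $L^2$ have integral at most $cL^2\eta(D+\tau_n|\Gamma|)$.

It remains to bound $\mathcal R$. Since $Z$ is affine on each triangle,
\[
[\nG\zeta]+[\nG^2\zeta]\le cL^2\big([f]\,|\nG Z|+\tau_n(1+[V])\big).
\]
Moreover $[f]\le f+2Lh$ pointwise. Hence Lemma \ref{lem:cons} and Young's inequality yield
\begin{align*}
|\mathcal R|&\le cL^2h\int_\Gamma(1+[V])\,[f]\,|\nG Z|+cL^2h\tau_n\int_\Gamma(1+[V])^2\\
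&\le\frac18\int_\Gamma\varphi|\nG Z|^2+cL^2h^2\int_\Gamma|\nG Z|^2+cL^4(h^2+h\tau_n)\int_\Gamma\big(1+[V]^2\big).
\end{align*}
By \eqref{eq:eta} and \eqref{eq:corner}, the last two terms are at most $cL^4\eta(D+\tau_n|\Gamma|)$.

We insert these bounds and \eqref{eq:b2} in \eqref{eq:b1}. The terms in $|P\nabla f|^2$ cancel. The coefficient of $\tau_n\varphi|V|^2$ is $-\frac13$, and that of $\varphi|\nG Z|^2$ is $\frac58-1+\frac1{16}+\frac1{16}+\frac18=-\frac18$. This proves \eqref{eq:brakke}.
\end{proof}

\section{Error analysis of finite element scheme}

We now compare a discrete flow with the viscosity solution. There is no lift from $\Gamma_h(t)$ to $\Gamma(t)$ once the topology has changed. We therefore measure how much discrete area, and how much wrongly enclosed volume, lies away from the zero set of $u$.

We will assume that the initial surface satisfies, for some $A>0$,
\begin{equation}\label{eq:init}
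|\Gamma^0|\le A,\qquad\Gamma^0\subset\{|u_0|\le h\},\qquad w^0=\chi(0)\ \text{ on }\{|u_0|>h\}.
\end{equation}
Our main results are the following.

\begin{theorem}[Error bound]\label{thm:error}
Let $u$ solve \eqref{eq:ls} with data satisfying \eqref{eq:u0}, and let $T>0$. Consider a discrete flow satisfying \eqref{eq:init}, with $\tau+h^2/\tau\le1$ and $\E\le1$. Then, for all $t\in[0,T]$ and $\delta\in(0,1]$,
\begin{equation}\label{eq:error}
\big|\Gamma_h(t)\cap\{|u(\cdot,t)|\ge\delta\}\big|+\int_{\{|u(\cdot,t)|\ge\delta\}}|w_h(t)-\chi(t)|\dd x\le Ce^{C/\delta^2}\Big(\tau+\frac{h^2}{\tau}+\E\Big),
\end{equation}
where $C$ depends only on $A$, $R$ and $T$.
\end{theorem}

\begin{theorem}[Convergence]\label{thm:conv}
Consider a sequence of discrete flows as in Theorem \ref{thm:error}, with $A$ fixed and $\tau+h^2/\tau+\E\to0$. Suppose that the level set flow is not fat at a time $t\in[0,T]$.
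\begin{enumerate}
\item[(i)] We have $w_h(t)\to\chi(t)$ in $L^1(\R^3)$. If the flow is not fat at any time in $[0,T]$, the convergence is uniform in $t$.
\item[(ii)] Suppose also that
\begin{equation}\label{eq:noloss}
\limsup|\Gamma^0|\le\Per(\Omega(t))+\int_0^t\int_{\Gamma_{\rm reg}(s)}H^2\dd s .
\end{equation}
Then, for every bounded continuous function $g$ on $\R^3\times\mathbb S^2$,
\begin{equation}\label{eq:varifold}
\int_{\Gamma_h(t)}g(x,\nu)\to\int_{\partial^*\Omega(t)}g(x,\nu).
\end{equation}
On the right, $\partial^*$ is the reduced boundary and $\nu$ its outward normal. In particular, $|\Gamma_h(t)|$ converges to the perimeter $\Per(\Omega(t))$.
\end{enumerate}
\end{theorem}

\subsection{Splitting the error}

By \eqref{eq:energy} and \eqref{eq:iso},
\begin{equation}\label{eq:apriori}
|\Gamma^n|+\sum_{j<N}D^j+\norm{w^n}_{L^1}+\norm{w^n}_{L^{3/2}}\le C .
\end{equation}
The left-hand side of \eqref{eq:error} is thus bounded by $C$. If $h>\delta/2$, then $\eta>\delta$ and there is nothing to prove. We therefore assume that $h\le\delta/2$.

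We treat the exterior and the interior of the flow separately. Let $f$ be one of the two barriers of Lemma \ref{lem:barrier}, and write $f_n=f(\cdot,t_n)$. Let $\beta$ be the value of $\chi$ where $f>0$, so that $\beta=0$ for the sign $+$ and $\beta=1$ for the sign $-$. In the second case $f$ vanishes for $|x|\ge R$. With $\omega(x)=(1+|x|^2)^{-1}$, we define
\begin{gather*}
M^n=\int_{\Gamma^n}f_n^2,\qquad Q^n=\int_{\Gamma^n}f_{n+1}^2\big(\tau_n|V^n|^2+|\nG Z^n|^2\big),\\
G^n=\int_{\R^3}|w^n-\beta|\,\omega f_n^2\dd x .
\end{gather*}
It follows from \eqref{eq:init} and \eqref{eq:f1} that $M^0=G^0=0$.

\subsection{Error bounds}

\begin{lemma}\label{lem:area}
We have
\begin{equation}\label{eq:MQ}
\max_nM^n+\sum_{n<N}Q^n\le C_\delta(\eta+\E).
\end{equation}
Consequently, for every $\delta\in(0,1]$ and $t\in[0,T]$,
\begin{equation}\label{eq:areaerr}
\big|\Gamma_h(t)\cap\{|u(\cdot,t)|\ge\delta\}\big|\le C_\delta(\eta+\E).
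\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:f1}, for $t_n\le t\le t_{n+1}$,
\begin{equation}\label{eq:ftime}
|f(\cdot,t)^2-f_n^2|\le c\delta^{-2}\tau_n,\qquad f_{n+1}^2\le f_n^2+2\tau_n(f\partial_tf)(\cdot,t_{n+1})+c\delta^{-4}\tau_n^2 .
\end{equation}
We apply Theorem \ref{thm:brakke} to $f_{n+1}$, with $L=c\delta^{-3}$, and \eqref{eq:remesh} to $f_{n+1}^2/(2L)$. Together with \eqref{eq:ftime} and \eqref{eq:apriori}, this gives
\begin{align*}
M^{n+1}+\tfrac18Q^n&\le M^n+2\tau_n\int_{\Gamma^n}\big(f\,(\partial_tf-P:D^2f)\big)(\cdot,t_{n+1})\\
&\qquad+C\delta^{-12}\big(\eta(D^n+\tau_n)+e_n\big).
\end{align*}
Inequality \eqref{eq:f2} holds whatever the planes of the triangles are. Using it, and \eqref{eq:ftime} once more, we obtain
\[
M^{n+1}+\tfrac18Q^n\le(1+c\delta^{-2}\tau_n)M^n+C\delta^{-12}\big(\eta(D^n+\tau_n)+e_n\big).
\]
The discrete Gronwall inequality and \eqref{eq:apriori} prove \eqref{eq:MQ}.

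Since $f=1$ on $\{\pm u\ge\delta\}$, the bound \eqref{eq:areaerr} follows from \eqref{eq:MQ} and \eqref{eq:ftime} on adding the results for the two signs. As noted above, it also holds when $h>\delta/2$.
\end{proof}

\begin{lemma}\label{lem:vol}
We have $\max_nG^n\le C_\delta(\eta+\E)$.
\end{lemma}

\begin{proof}
By \eqref{eq:remesh} and the triangle inequality, $G^{n+1}\le e_n+E_1+E_2$, where
\[
E_1=\int_{\R^3}|\widehat w^{n+1}-w^n|\,\omega f_{n+1}^2\dd x,\qquad E_2=\int_{\R^3}|w^n-\beta|\,\omega f_{n+1}^2\dd x .
\]

We estimate $E_1$ with \eqref{eq:tvol}, writing $Z=Z^n$. The integral of $\omega$ along any line is at most $\pi$, so $|Z|\int_0^1\omega(x+sZ)\dd s\le\min\{|Z|,\pi\}$. Also $f_{n+1}(x+sZ)^2\le2f_{n+1}(x)^2+4L^2\theta(Z)$ for $0\le s\le1$. Therefore
\[
E_1\le c\int_{\Gamma^n}f_{n+1}^2\big(|Z|+|\nG Z|^2\big)+cL^2\int_{\Gamma^n}\theta(Z)\big(1+|\nG Z|^2\big).
\]
Since $2|Z|\le\tau_n+\tau_n|V^n|^2$, Lemma \ref{lem:jump} and \eqref{eq:ftime} give
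\[
E_1\le c(\tau_nM^n+Q^n)+C_\delta\,\eta(D^n+\tau_n).
\]

For $E_2$, we average \eqref{eq:f2} over the three coordinate planes, which gives $\partial_tf\le\frac23\Delta f+c\delta^{-2}f$. With $\varphi=f_n^2$, it follows that
\[
f_{n+1}^2\le(1+c\delta^{-2}\tau_n)\varphi+\tfrac23\tau_n\Delta\varphi+c\delta^{-4}\tau_n^2 .
\]
If $\beta=1$, the last term is needed only for $|x|\le R$. In both cases, by \eqref{eq:apriori}, it contributes at most $C\delta^{-4}\tau_n^2$ to $E_2$.

Next we write $\omega\Delta\varphi=\nabla\cdot(\omega\nabla\varphi-\varphi\nabla\omega)+\varphi\Delta\omega$ and note that $|\nabla\omega|\le\omega$ and $|\Delta\omega|\le6\omega$. One of $|w^n-\beta|$ and $\varphi$ has compact support, and the total variation measure of $|w^n-\beta|$ is at most $|Dw^n|$. Integrating by parts and using \eqref{eq:iso} and \eqref{eq:f1}, we find
\[
\int_{\R^3}|w^n-\beta|\,\omega\Delta\varphi\dd x\le c\delta^{-1}\big|\Gamma^n\cap\{|u(\cdot,t_n)|\ge\delta/2\}\big|+6G^n .
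\]
The area on the right is bounded by \eqref{eq:areaerr} with $\delta/2$ in place of $\delta$. Altogether,
\[
G^{n+1}\le(1+c\delta^{-2}\tau_n)G^n+c(\tau_nM^n+Q^n)+C_\delta\big(\eta D^n+\tau_n(\eta+\E)\big)+e_n .
\]
The result follows from \eqref{eq:MQ}, \eqref{eq:apriori} and the discrete Gronwall inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:error}]
The first term in \eqref{eq:error} is bounded in \eqref{eq:areaerr}. On the cube $[-R,R]^3$ the weight $\omega$ is bounded below. The part of the second term coming from this cube is therefore controlled by Lemma \ref{lem:vol} and \eqref{eq:ftime}, applied for both signs.

The rest of $\R^3$ is covered by the six half-spaces $U=\{\pm x_i>R\}$, on which $u=1$ and $\chi=0$. By even reflection, the Sobolev inequality gives
\[
\int_U|w_h(t)|\dd x\le\int_U|w_h(t)|^{3/2}\dd x\le c\,|\Gamma_h(t)\cap U|^{3/2}\le C\,|\Gamma_h(t)\cap U| .
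\]
A further use of \eqref{eq:areaerr} completes the proof.
\end{proof}

\subsection{Convergence of volume, area and normals}

For the second part of Theorem \ref{thm:conv} we need to know that the scheme dissipates at least as much area as the regular part of the flow.

\begin{lemma}\label{lem:diss}
For a sequence of discrete flows as in Theorem \ref{thm:conv} and any $t\in[0,T]$,
\[
\limsup|\Gamma_h(t)|+\int_0^t\int_{\Gamma_{\rm reg}(s)}H^2\dd s\le\limsup|\Gamma^0| .
\]
\end{lemma}

\begin{proof}
We write $\iint$ for $\int_0^t\int_{\Gamma_h(s)}\cdot\dd s$. By \eqref{eq:apriori}, $\iint|V_h|^2\le C$ and $\iint\tau|\nG V_h|^2\le C$. Hence, for a fixed field $\xi\in C_c^\infty(\R^3\times(0,t);\R^3)$, Lemma \ref{lem:cons} gives
\begin{equation}\label{eq:firstvar}
\Big|\iint V_h\cdot\xi+P:D\xi\Big|\le c(\xi)\iint\big(\tau|\nG V_h|+h|V_h|+h\big)\to0 .
\end{equation}

Fix a compact set of regular points with times in $(0,t)$. It has a bounded open neighbourhood $O\subset\R^3\times(0,t)$ in which every zero of $u$ is regular and the signed distance $d$ to $\Gamma(s)$, with the sign of $u$, is smooth. Choose $\lambda\in C_c^\infty(O;[0,1])$ equal to one on the compact set. Since $d$ vanishes where $u$ does, \eqref{eq:areaerr} implies that $\iint1_{\operatorname{supp}\lambda}\,d^2\to0$.

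Taking $\xi=\lambda^2d\,\nabla d$ in \eqref{eq:firstvar}, we deduce that $\iint\lambda^2|P\nabla d|^2\to0$. Let $P_d=\id-\nabla d\otimes\nabla d$. As $|P-P_d|^2=2|P\nabla d|^2$, this says that $\iint\lambda^2|P-P_d|^2\to0$.

Now take $\xi=\lambda^2\Delta d\,\nabla d$. Then $|D\xi|$ is bounded by a constant times $\lambda$, and $P_d:D\xi=\lambda^2(\Delta d)^2\ge|\xi|^2$. From $|V_h|^2\ge-2V_h\cdot\xi-|\xi|^2$ and \eqref{eq:firstvar} we obtain
\[
\iint1_{\operatorname{supp}\lambda}\,|V_h|^2\ge\iint\lambda^2(\Delta d)^2-o(1).
\]
The set $O\cap\{u=0\}$ has measure zero. So Theorem \ref{thm:error} and the $L^{3/2}$ bound in \eqref{eq:apriori} show that $w_h\to\chi$ in $L^1(O)$. With $\xi'=\lambda^2(\Delta d)^2\nabla d$, identity \eqref{eq:wind} gives
\[
\iint\lambda^2(\Delta d)^2\ge\iint\xi'\cdot\nu=\int_Ow_h\nabla\cdot\xi'\dd x\dd s\to\int_0^t\int_{\Gamma_{\rm reg}(s)}\lambda^2H^2\dd s .
\]
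For small $\tau$ the support of $\lambda$ lies in $\{s<t-\tau\}$, and then \eqref{eq:energy} yields
\[
|\Gamma_h(t)|+\iint1_{\operatorname{supp}\lambda}\,|V_h|^2\le|\Gamma^0|+\E .
\]
We pass to the limit and then exhaust the regular points by compact sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
By Theorem \ref{thm:error}, H\"older's inequality and \eqref{eq:apriori}, for $0<\delta<1$,
\[
\norm{w_h(t)-\chi(t)}_{L^1(\R^3)}\le C_\delta(\eta+\E)+C\big(\vol\{|u(\cdot,t)|\le\delta\}\big)^{1/3}.
\]
As $\delta\to0$ the volume on the right decreases to $\vol\Gamma(t)=0$. It is upper semicontinuous in $t$, so by Dini's theorem it tends to zero uniformly if the flow is not fat at any time in $[0,T]$. This proves (i).

Under \eqref{eq:noloss}, Lemma \ref{lem:diss} gives $\limsup|\Gamma_h(t)|\le\Per(\Omega(t))$. We finish with Reshetnyak's argument. Let $W_h$ be the measure on $\R^3\times\mathbb S^2$ defined by the left-hand side of \eqref{eq:varifold}, and let $W$ be a weak-$*$ limit of a subsequence. Its mass is at most $\Per(\Omega(t))$. By \eqref{eq:wind} and (i),
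\[
\int\xi(x)\cdot\nu\dd W(x,\nu)=\int_{\partial^*\Omega(t)}\xi\cdot\nu\qquad\text{for all }\xi\in C^1_c(\R^3;\R^3).
\]
The vector measure on the right has total variation $\Per(\Omega(t))$. So the projection of $W$ to $\R^3$ is the area measure of $\partial^*\Omega(t)$, and over almost every point the mean of $\nu$ is the outward unit normal. A probability measure on $\mathbb S^2$ whose mean is a unit vector is a point mass. Thus $W$ is the measure on the right-hand side of \eqref{eq:varifold}. The whole sequence therefore converges, and so do the masses, which gives \eqref{eq:varifold} for all bounded continuous $g$.
\end{proof}

\section{Examples}

In this section $\Gamma(0)$ is the smooth boundary of a bounded open set, and $u_0$ is its signed distance function truncated at $\pm1$. We start from the usual polyhedral interpolations of $\Gamma(0)$ by shape regular triangles of diameter at most $h$ \cite{DziEll07}. For small $h$ they satisfy \eqref{eq:init}, and their areas converge to $|\Gamma(0)|$. Subdivision affects neither property. We run the scheme with the refinement loop and no other remeshing, so that $\E=0$, and let $\tau+h^2/\tau\to0$. For instance, one may take $\tau=h$.

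\subsection{Mean convex surfaces}

Suppose that $H>0$ on $\Gamma(0)$. This class includes dumbbells whose necks pinch off and thin tori which collapse to a circle. White \cite{Whi00} proved that $\Gamma(t)$ is then the boundary of $\{u(\cdot,t)\le0\}$, and that the points of the flow with $t>0$ which are not regular form a set of parabolic Hausdorff dimension at most one. In particular the flow is never fat. Metzger and Schulze \cite{MetSch08} proved that the area measures of $\partial^*\Omega(t)$ are continuous in time and satisfy Brakke's inequality with equality. With a constant test function, this gives
\[
\Per(\Omega(t))+\int_0^t\int_{\Gamma_{\rm reg}(s)}H^2\dd s=|\Gamma(0)|\qquad\text{for all }t\ge0 .
\]
Both parts of Theorem \ref{thm:conv} therefore apply.

\begin{corollary}
If $\Gamma(0)$ has positive mean curvature, then for every $T>0$ we have $w_h(t)\to\chi(t)$ in $L^1(\R^3)$ uniformly on $[0,T]$, and \eqref{eq:varifold} holds at every $t\in[0,T]$, including the singular times.
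\end{corollary}

\subsection{Generic surfaces}

Let $\Gamma(0)$ have any shape and genus. For small $|a|$, the parallel surface $\{u_0=a\}$ is smooth, and by Proposition \ref{prop:ls} its level set flow is $\{u=a\}$. These subsets of space-time are disjoint, so at most countably many of them have positive measure. Theorem \ref{thm:conv}(i) gives the following.

\begin{corollary}
For all but countably many small $a$, the scheme started from the parallel surface $\{u_0=a\}$ satisfies $w_h(t)\to1_{\{u(\cdot,t)<a\}}$ in $L^1(\R^3)$ for almost every $t\in[0,T]$, for every $T>0$.
\end{corollary}

\subsection{A change of topology}

Suppose that a connected mean convex surface has split into several components by time $t$. Moving nodes and subdividing triangles preserve connectedness, so $\Gamma_h(t)$ is still connected and cannot converge to $\Gamma(t)$ in the Hausdorff distance. The area bound in Theorem \ref{thm:error} therefore cannot be improved to a bound on that distance. The discrete surface keeps a bridge between the components, and Theorem \ref{thm:error} shows that the part of this bridge at a fixed positive distance from $\Gamma(t)$ has area $O(\tau+h^2/\tau)$.

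\end{document}
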